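\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{float}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\op}{\mathrm{op}}
\allowdisplaybreaks

\title{Approximating Nearest Neighbors and $(k,\ell)$-Median Clustering\\ for Polygonal Curves in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2020, Buchin, Driemel and Rohde gave an approximation scheme for $(k,\ell)$-median clustering of polygonal curves in $\R^d$ under the Fr\'echet distance. Its running time is exponential in the number $k$ and the complexity $\ell$ of the centers. Even for a constant approximation factor, the known algorithms are exponential in $\ell$ or compare each of the $n$ input curves with $k$ centers. We remove this bottleneck. For constant $d$, we find $(3+\eps)$-approximate nearest neighbors for $n$ curves among $n$ other curves, all of complexity $m$, in time $O(n^{2-\kappa})+(m/\eps)^{O(\log m)}$, where $\kappa>0$ depends only on $d$. The factor $3$ is optimal under the Orthogonal Vectors Hypothesis. As a consequence, we approximate $(k,\ell)$-median and $(k,\ell)$-center clustering within a constant factor in time $\widetilde O(n(k^{1-\kappa}+\ell^{O(\log \ell)}+m^3))$, for all $k$ and $\ell$. The same method finds $3$-approximate nearest neighbors for $n$ points among $n$ points of $\ell_\infty^d$ in time $O(n^{2-\kappa})+d^{O(1)}$, with an absolute constant $\kappa$. The best factor previously known in such time was Indyk's $O(\log\log d)$. Our main tool is a low-rank matrix, adapted to the input, that is large on every close pair and small on average.
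\end{abstract}

\section{Introduction}

Trajectories and time series are commonly modeled as polygonal curves and compared by the Fr\'echet distance. To summarize a collection of $n$ such curves, Driemel, Krivo\v{s}ija and Sohler~\cite{DKS} proposed to choose $k$ center curves of at most $\ell$ vertices each. In $(k,\ell)$-median clustering one minimizes the sum of the distances from the input curves to their nearest centers, and in $(k,\ell)$-center clustering the largest of these distances. Approximation schemes for the median objective are known when $k$ and $\ell$ are constants~\cite{DKS,BDR,CH}. A large and varied collection, however, calls for many centers with many vertices.

In that regime even the most basic step is expensive, namely to assign every curve to a nearby center. In a general metric space, a constant-factor approximation of $k$-median requires $\Omega(nk)$ distance evaluations~\cite{MP}. For Euclidean points, approximate nearest neighbor search avoids this cost. For curves, the corresponding data structures are efficient only if the curves are very short or the approximation factor is very large.

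Part of the difficulty is already present for curves whose vertices are aligned in advance. Their distance is then a maximum norm, and to the best of our knowledge no constant-factor approximation of all nearest neighbors in time $n^{2-\Omega(1)}d^{O(1)}$ was known for $\ell_\infty^d$. In this paper we obtain the optimal constant, both for the maximum norm and, up to an arbitrarily small $\eps$, for the Fr\'echet distance.

\subsection{Related Work}

Buchin, Driemel and Rohde~\cite{BDR} gave a $(1+\eps)$-approximation for $(k,\ell)$-median in $\R^d$ that uses centers of complexity $2\ell-2$. Cheng and Huang~\cite{CH} reduced this complexity to $\ell$. Both running times are exponential in $k$ and $\ell$. The constant-factor algorithms that are polynomial in $\ell$ combine curve simplification with clustering in general metrics~\cite{BDG,BDS}, and so take $\Omega(nk)$ time. Near-linear time for arbitrary $k$ has been achieved for the discrete Fr\'echet distance and constant $\ell$~\cite{DHPS,DHPSY}. A single Fr\'echet distance can now be approximated much faster than it can be computed~\cite{vdHO,HWZ}, but this does not reduce the number of pairs to be compared.

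Indyk~\cite{Indyk02} gave the first approximate nearest neighbor structure for the discrete Fr\'echet distance. Its space is exponential in a power of the complexity $m$. Driemel and Silvestri~\cite{DS} obtain near-linear space with approximation factor $O(m)$. Factor $1+\eps$ is possible with space exponential in the complexity of the queries, for both the discrete~\cite{FFK} and the continuous distance~\cite{BDNP,CHann}. Bringmann, Driemel, Nusser and Psarros~\cite{BDNP} study the total time for $n$ input curves and $n$ queries on the line. They show that below factor $3$ an exponential dependence on the complexity is necessary under the Orthogonal Vectors Hypothesis. They point out that above $3$ their algorithms remain exponential, with no matching lower bound.

For $\ell_\infty^d$, Indyk~\cite{Indyk01} achieves factor $O(\log\log d)$ with almost linear space, and factor $3$ with space $n^{O(\log d)}$. His trade-off is optimal for decision trees~\cite{ACP}. For $d=c\log n$, Chan~\cite{Chan} answers $n$ exact queries in time $n^{2-1/O(\log c)}$.

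Our algorithms use several known ideas. Valiant~\cite{Valiant} finds the few large entries of a low-rank matrix by adding up groups of rows and columns and applying fast matrix multiplication; see also~\cite{ACW}. Our construction of the matrix follows the pattern of the weak regularity lemma of Frieze and Kannan~\cite{FK}. That such weak approximations control the \emph{square} of a matrix was used by Lov\'asz and Szegedy~\cite{LS}. Signed flows as a linear description of connectivity come from span programs~\cite{KW,BR}, and the recursive halving of a path is due to Savitch~\cite{Savitch}. Treating dense balls separately is central in~\cite{Indyk01}, and we do so with the sampling step of Thorup and Zwick~\cite{TZ}.

\subsection{Our Contributions}

We explain the main idea for point sets $X,Y\subset\ell_\infty^d$, in which we look for the pairs at distance at most $1$. Points of $X$ with many others within distance $2$ are represented well by a random sample, at the price of a factor $3$. So we may assume that almost all pairs in $X$ are at distance more than $2$.

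Start with the all-ones matrix $K$ on $X\times Y$. Each coordinate rules out some pairs, and the entries of these pairs may be changed at will. As long as the restriction of $K$ to the entries ruled out by one coordinate has a large singular value, we subtract a rank-one matrix on these entries. This lowers the Frobenius norm, so it happens only a few times, and $K$ can be kept of low rank. Now suppose that $x,x'\in X$ differ by more than $2$ in some coordinate. Then this \emph{one} coordinate rules out every $y$, for $x$ or for $x'$. It follows that, at the end, $KK^\top$ is small on average over the far pairs. Since these are almost all pairs, $K$ itself must be small. But $K$ still equals $1$ on every close pair, and fast matrix multiplication finds these entries.

For curves we must also deal with the unknown matching. We replace each entry of $K$ by a signed flow in a network whose paths encode matchings. The network has quasi-polynomial size, independent of the lengths of the edges. We obtain the following results.

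\begin{theorem}\label{thm:continuous}
For every constant $d$ there is a $\kappa>0$ with the following property. Given $\eps\in(0,1/2]$ and two sets $X,Y$ of at most $n$ polygonal curves in $\R^d$, of complexity at most $m\geq2$, we can compute for every $y\in Y$ a curve $x\in X$ with
\[ d_F(x,y)\le(3+\eps)\min_{x'\in X}d_F(x',y) \]
in total expected time $O(n^{2-\kappa})+(m/\eps)^{O(\log m)}$. In the same time we can compute a $(5+2\eps)$-spanner of $X$. The output is always correct.
\end{theorem}

\begin{theorem}\label{thm:discrete}
There is an absolute constant $\kappa>0$ such that, for the discrete Fr\'echet distance in $\ell_\infty^d$ with arbitrary $d$, the same tasks can be solved with factors $3$ and $5$ in expected time $O(n^{2-\kappa})+d^{O(1)}m^{O(\log m)}$. For points of $\ell_\infty^d$, that is for $m=1$, the time is $O(n^{2-\kappa})+d^{O(1)}$.
\end{theorem}

\begin{theorem}\label{thm:clustering}
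For every constant $d$ there is a $\kappa>0$ with the following property. Given $n$ polygonal curves in $\R^d$ of complexity at most $m$, and any $k\le n$ and $\ell\ge2$, we can compute $k$ curves of complexity at most $\ell$ and an assignment of the input to them in expected time
\[ \widetilde O\big(n\,(k^{1-\kappa}+\ell^{O(\log\ell)}+m^3)\big). \]
With high probability, the cost of the assignment is within an absolute constant factor of the optimal $(k,\ell)$-median cost. The same holds for $(k,\ell)$-center.
\end{theorem}

For fixed $\eps$, Theorem~\ref{thm:continuous} is strongly subquadratic up to complexity $m=2^{\Omega(\sqrt{\log n})}$, whereas a running time exponential in $m$ allows only $m=O(\log n)$. All queries must be known in advance. The constant $\kappa$ is tiny, and we make no attempt to optimize it.

\subsection{Organization}

Section~\ref{sec:flows} contains the construction of the low-rank matrix for an abstract network. In Section~\ref{sec:halving} we build networks that encode matchings. We apply them to the discrete Fr\'echet distance in Section~\ref{sec:discrete} and to the continuous one in Section~\ref{sec:continuous}. The clustering algorithm follows in Section~\ref{sec:median}.

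\section{Preliminaries}

We work in the real RAM model. We write $[a]=\{1,\dots,a\}$ and $\log=\log_2$, and $\widetilde O$ hides factors polylogarithmic in the input size. Sets of curves may contain repeated elements. Norms of vectors are Euclidean unless stated otherwise.

\begin{definition}[polygonal curve]
Vertices $x_1,\dots,x_m\in\R^d$ define a polygonal curve $x\colon[1,m]\to\R^d$ of complexity $m$, by $x(a)=x_a$ and linear interpolation. We write $x_{a,i}$ for the $i$th coordinate of $x_a$, and $x[s,t]$ for the restriction of $x$ to $[s,t]$. Edge $a$ of $x$ is $x[a,a+1]$.
\end{definition}

\begin{definition}[Fr\'echet distance]
The free space of curves $x,x'$ at radius $R$ is the set $\{(s,s'):\norm{x(s)-x'(s')}\le R\}$. A point is reachable if it is joined to $(1,1)$ by a path in the free space that is monotone in both coordinates. The Fr\'echet distance $d_F(x,x')$ is the least $R$ for which the pair of final parameters is reachable. The discrete Fr\'echet distance $d_{dF}$ is defined in the same way with integer points and steps $(1,0)$, $(0,1)$ and $(1,1)$.
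\end{definition}

Both distances satisfy the triangle inequality, and neither changes when a vertex is repeated. We use the following facts from Alt and Godau~\cite{AG}. The free space is convex within each cell $[a,a+1]\times[a',a'+1]$. The reachable points on each side of a cell form a closed, possibly empty, interval. For constant $d$, the distance $d_F$ can be computed in time $O(m^2\log m)$.

\begin{definition}[$(k,\ell)$-clustering]
Given a set $T$ of curves, the $(k,\ell)$-median problem asks for a set $C$ of $k$ curves of complexity at most $\ell$ that minimizes $\sum_{\tau\in T}\min_{c\in C}d_F(\tau,c)$. In the $(k,\ell)$-center problem the sum is replaced by a maximum.
\end{definition}

A \emph{$t$-spanner} of a set of curves is a graph on this set, with edges weighted by distance, whose shortest paths exceed the distances by a factor of at most $t$.

For matrices, $\norm{\cdot}_F$ is the Frobenius norm, $\norm{\cdot}_\op$ is the spectral norm and $\circ$ is the entrywise product. A matrix has \emph{width} $R$ if it is stored as a product $PQ^\top$, where $P$ and $Q$ have at most $R$ columns. Widths add under sums and multiply under entrywise products.

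\begin{definition}[multiplier norm]
The multiplier norm of a matrix $M$ is
\[ \norm{M}_\circ=\max_{A\ne0}\ \norm{M\circ A}_\op/\norm{A}_\op. \]
\end{definition}

This is a norm, and $\norm{M\circ M'}_\circ\le\norm{M}_\circ\norm{M'}_\circ$. A Boolean matrix with constant rows has multiplier norm at most $1$. The next bound is classical, cf.~\cite{KP}.

\begin{lemma}\label{lem:interval}
Let $M$ be a Boolean matrix with at most $n$ columns. If the columns can be ordered so that the ones in each row are consecutive, then $\norm{M}_\circ\le2(1+\log n)$.
\end{lemma}
\begin{proof}
The matrix $M$ is the difference of two Boolean matrices in which the ones of each row form a prefix. A prefix is a disjoint union of dyadic intervals, at most one of each length. So each of the two matrices is a sum of at most $1+\log n$ matrices $M_t$, where each row of $M_t$ is zero or the indicator of a dyadic interval of length $2^t$. Up to a permutation of the rows, $M_t\circ A$ is block diagonal, and its blocks are submatrices of $A$. Hence $\norm{M_t}_\circ\le1$.
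\end{proof}

We also need the following two results.

\begin{theorem}[Coppersmith~\cite{Cop}]\label{thm:fmm}
For every fixed $\zeta>0$, an $s\times s^{0.17}$ matrix can be multiplied by an $s^{0.17}\times s$ matrix with $O(s^{2+\zeta})$ arithmetic operations.
\end{theorem}

\begin{theorem}[cuttings~\cite{Chazelle,Mat}]\label{thm:cutting}
Let $D$ be a constant. Given $s$ hyperplanes in $\R^D$, counted with multiplicity, and $r\ge1$, we can cover $\R^D$ in time $O(sr^D)$ by $O(r^D)$ closed, full-dimensional and possibly unbounded simplices, such that the interior of each simplex meets at most $s/r$ of the hyperplanes.
\end{theorem}

\section{Listing Connected Pairs by Low-Rank Flows}\label{sec:flows}

In Sections~\ref{sec:flows} to~\ref{sec:continuous}, $X$ and $Y$ are sets of size at most $n$, and
\[ N=\lceil n^\kappa\rceil \]
for a sufficiently small constant $\kappa>0$. We assume that $n$ exceeds a suitable constant.

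\begin{definition}[network]
A network is a directed acyclic multigraph with one source, one sink and edge set $E$, together with a matrix $V_e\in\{0,1\}^{X\times Y}$ for each $e\in E$. Edge $e$ is blocked for $(x,y)$ if $V_e(x,y)=1$. The pair $(x,y)$ is connected if some directed path from the source to the sink has no edge that is blocked for it.
\end{definition}

A \emph{flow} is a vector $f\in\R^E$, with entries of either sign, such that inflow equals outflow at every node except the source and the sink. Flows may use blocked edges. The value of $f$ is $\val(f)=\langle b,f\rangle$, where $b$ is the indicator vector of the edges that leave the source.

The next definition generalizes the observation that, for two far points of $\ell_\infty^d$, a single coordinate rules out every $y$ for one of them.

\begin{definition}[separation]\label{def:sep}
A network separates a set $\Phi\subseteq X\times X$ if there are functions $\chi_{e,e'}\colon X\times X\times Y\to\{0,1\}$, for $e,e'\in E$, that vanish for $(x,x')\notin\Phi$ and satisfy the following conditions.
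\begin{enumerate}
\item[(S1)] For all $(x,x')\in\Phi$, all $y\in Y$ and all flows $f,f'$,
\[ \val(f)\val(f')=\sum_{e,e'\in E}\chi_{e,e'}(x,x',y)\,f_e\,f'_{e'}. \]
\item[(S2)] If $\chi_{e,e'}(x,x',y)=1$, then $V_e(x,y)=1$ or $V_{e'}(x',y)=1$.
\item[(S3)] Every slice of $\chi_{e,e'}$ has multiplier norm at most $N$. Here a slice is an $X\times Y$ matrix obtained by fixing the first or the second argument.
\end{enumerate}
\end{definition}

The set $\Phi$ and the functions $\chi_{e,e'}$ appear only in the analysis.

Algorithm~\ref{alg:pairs} works with arrays $H\in\R^{E\times X\times Y}$. We view such an array both as a matrix $H_e$ for each edge and as a vector $H(x,y)\in\R^E$ for each pair. Inner products and Frobenius norms of arrays are taken over all entries. Let $B$ be the array with $B(x,y)=b$ for all pairs. Let $\Pi$ be the orthogonal projection of $\R^E$ onto the space of flows, applied to each pair separately.

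\begin{algorithm}[H]
\caption{Connected Pairs by Low-Rank Flows}\label{alg:pairs}
\begin{algorithmic}[1]
\Procedure{Connected-Pairs}{a network with at most $N$ edges}
\State $Z\gets0$
\Loop
  \State $H\gets\Pi(B-Z)$, \ $W\gets\norm{H}_F^2$, \ $A_e\gets H_e\circ V_e$ for all $e\in E$
  \If{$W\le8n^2/N^6$} leave the loop\label{line:good}
  \ElsIf{$\langle H,B\rangle<W/2$}
     \State $Z\gets\big(1-W/(8Nn^2)\big)Z$\label{line:shrink}
  \ElsIf{some $A_e$ has a row $v^\top$ with $\norm{A_ev}>N^{-25}n\norm{v}$}
     \State $Z_e\gets Z_e+\big(A_evv^\top/\norm{v}^2\big)\circ V_e$\label{line:add}
  \Else{} leave the loop\label{line:bad}
  \EndIf
\EndLoop
\State split each of $X$ and $Y$ into at most $\lceil n/N\rceil$ groups of size at most $N$
\State for all groups $X'\subseteq X$ and $Y'\subseteq Y$, compute $\sum_{(x,y)\in X'\times Y'}\norm{H(x,y)}^2$\label{line:fmm}
\State \Return the union of all $X'\times Y'$ whose sum is at least $1/N$
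\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:progress}
Algorithm~\ref{alg:pairs} updates $Z$ at most $N^{51}$ times, and $W\le Nn^2$ throughout.
\end{lemma}
\begin{proof}
Initially $W=\norm{\Pi B}_F^2\le Nn^2$. It suffices to show that each update lowers $W$ by at least $N^{-50}n^2$. Note that $\Pi H=H$, so $\langle H,\Pi Z'\rangle=\langle H,Z'\rangle$ for every array $Z'$.

In line~\ref{line:shrink}, let $s=W/(8Nn^2)$. The new array is $H+s(\Pi B-H)$, and its squared norm is
\[ W+2s(\langle H,B\rangle-W)+s^2\norm{\Pi B-H}_F^2\le W-sW+4Nn^2s^2=W-\frac{W^2}{16Nn^2}. \]
Since $W>8n^2/N^6$, the decrease exceeds $N^{-13}n^2$.

In line~\ref{line:add}, let $Z'$ be the array added to $Z$, and let $\sigma=\norm{A_ev}/\norm{v}$. Then $\langle H,Z'\rangle=\langle A_e,A_evv^\top\rangle/\norm{v}^2=\sigma^2$ and $\norm{Z'}_F^2\le\sigma^2$. Therefore $\norm{H-\Pi Z'}_F^2\le W-\sigma^2<W-N^{-50}n^2$.
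\end{proof}

We now prove the guarantee of the algorithm. This is the central step of the paper.

\begin{theorem}\label{thm:pairs}
Algorithm~\ref{alg:pairs} returns every connected pair. If the network separates a set $\Phi$ that misses at most $n^2/N^{14}$ pairs of $X\times X$, then it returns at most $8n^2/N^3$ pairs.
\end{theorem}
\begin{proof}
At all times, $Z_e(x,y)=0$ whenever $V_e(x,y)=0$. Let $(x,y)$ be connected, and let $p$ be the indicator vector of an unblocked path. Since $p$ is a flow,
\[ \langle H(x,y),p\rangle=\langle b-Z(x,y),p\rangle=\val(p)=1. \]
As $\norm{p}^2\le N$, we get $\norm{H(x,y)}^2\ge1/N$, and the pair is returned.

If the loop ends in line~\ref{line:good}, then at most $NW\le8n^2/N^5$ pairs of groups have sum at least $1/N$. These contain at most $8n^2/N^3$ pairs. It remains to show that, under the hypothesis on $\Phi$, the loop cannot end in line~\ref{line:bad}. Suppose that it does, and write $W=wn^2$. Then $w>8N^{-6}$ and $\langle H,B\rangle\ge W/2$. Moreover, summing over the rows $v^\top$ of $A_e$,
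\[ \norm{A_e}_\op^4\le\norm{A_eA_e^\top}_F^2=\sum_v\norm{A_ev}^2\le N^{-50}n^2\norm{A_e}_F^2\le N^{-49}n^4. \]
Hence $\norm{A_e}_\op\le N^{-12}n$ for every edge $e$.

Define the matrices $M(x,y)=\val(H(x,y))$ and $G=MM^\top$. The entries of $M$ sum to $\langle H,B\rangle$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:all}
\sum_{x,x'}G(x,x')=\sum_y\Big(\sum_xM(x,y)\Big)^2\ge\frac{(W/2)^2}{n}=\frac{w^2n^3}{4}.
\end{equation}

We first bound the contribution of the pairs outside $\Phi$. Since $\norm{b}^2\le N$, we have $\norm{G}_F\le\norm{M}_F^2\le NW$. Thus
\begin{equation}\label{eq:near}
\sum_{(x,x')\notin\Phi}G(x,x')\le\frac{n}{N^7}\cdot NW=N^{-6}wn^3.
\end{equation}

For the pairs in $\Phi$ we apply (S1) to the flows $H(x,y)$ and $H(x',y)$:
\[ \sum_{(x,x')\in\Phi}G(x,x')=\sum_{e,e'}\ \sum_{x,x',y}\chi_{e,e'}(x,x',y)\,H_e(x,y)\,H_{e'}(x',y). \]
Fix $e,e'$ and write $\chi=\chi_{e,e'}$. By (S2),
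\[ \chi(x,x',y)=\chi(x,x',y)\,V_e(x,y)+\chi(x,x',y)\,(1-V_e(x,y))\,V_{e'}(x',y). \]
Let $\mathbf 1\in\R^X$ be the all-ones vector. By (S3), the first term contributes
\[ \sum_{x'}\mathbf 1^\top\big(\chi(\cdot,x',\cdot)\circ A_e\big)H_{e'}(x',\cdot)\le\sqrt n\cdot N\cdot N^{-12}n\sum_{x'}\norm{H_{e'}(x',\cdot)}\le N^{-11}n^2\sqrt W. \]
For the second term we fix $x$ instead. It then has the same form, with the matrix $\chi(x,\cdot,\cdot)\circ A_{e'}$ and the vector $y\mapsto H_e(x,y)(1-V_e(x,y))$. The norm of this vector is at most $\norm{H_e(x,\cdot)}$, so the same bound holds. There are at most $N^2$ choices of $e,e'$, and hence
\begin{equation}\label{eq:far}
\sum_{(x,x')\in\Phi}G(x,x')\le2N^{-9}\sqrt w\,n^3.
\end{equation}
Together, \eqref{eq:all}, \eqref{eq:near} and \eqref{eq:far} give $w^2/4\le N^{-6}w+2N^{-9}\sqrt w$. But $N^{-6}<w/8$, so each term on the right is less than $w^2/8$. This is a contradiction.
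\end{proof}

Next we bound the running time.

\begin{theorem}\label{thm:pairstime}
Let $q$ be a constant, and let $\kappa$ be sufficiently small in terms of $q$. If every $V_e$ has width $N^q$, then Algorithm~\ref{alg:pairs} runs in time $O(n^2/N)$ plus the size of its output.
\end{theorem}
\begin{proof}
All exponents hidden below depend only on $q$. The matrix of $\Pi$ is computed in time $N^{O(1)}$. By Lemma~\ref{lem:progress}, the widths of the matrices $Z_e$ sum to at most $N^{51+q}$. So every $H_e$ and every $A_e$ has width $N^{O(1)}$. We store only the factors, from which $W$ and $\langle H,B\rangle$ are obtained in time $nN^{O(1)}$. If $A_e=PQ^\top$ and $u^\top$ is a row of $P$, then the corresponding row of $A_e$ is given by $v=Qu$, and
\[ \norm{v}^2=u^\top(Q^\top Q)u,\qquad\norm{A_ev}^2=u^\top(Q^\top Q)(P^\top P)(Q^\top Q)u. \]
Thus all rows can be examined, and the whole loop executed, in time $nN^{O(1)}$.

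The matrix $\sum_eH_e\circ H_e$ also has width $N^{O(1)}$. We add up the rows of its two factors within each group. Line~\ref{line:fmm} is then one matrix product with outer dimensions at most $\lceil n/N\rceil$ and inner dimension $N^{O(1)}$. For small $\kappa$, Theorem~\ref{thm:fmm} with $\zeta=\kappa$ computes it in time $O((n/N)^{2+\kappa})=O(n^2/N)$. For small $\kappa$ this also dominates $nN^{O(1)}$.
\end{proof}

\section{Networks for Matchings by Halving}\label{sec:halving}

A matching of two curves can be described by a sequence of labels, which record the position on $x$ at each vertex of $y$. The obvious network has one layer of nodes for each vertex of $y$. However, a signed flow can move backwards through these layers, and monotonicity is lost. We therefore use a series-parallel network, in which the labels are chosen in the order of a binary search.

\begin{definition}[test system]
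Let $L=2^h$. A test system consists of finite label sets $\Lambda_0,\dots,\Lambda_L$ with $|\Lambda_0|=|\Lambda_L|=1$, and of non-empty sets $\mathcal T(j,\lambda,\mu)$ of predicates on $X\times Y$, called tests, for $j\in[L]$, $\lambda\in\Lambda_{j-1}$ and $\mu\in\Lambda_j$. It accepts $(x,y)$ if there are labels $\lambda_j\in\Lambda_j$ such that $(x,y)$ passes all tests in $\mathcal T(j,\lambda_{j-1},\lambda_j)$ for all $j\in[L]$. Its size is $(2\max_j|\Lambda_j|)^h\cdot\max|\mathcal T(j,\lambda,\mu)|$.
\end{definition}

\begin{definition}[coloring]\label{def:coloring}
A $\gamma$-coloring for $\Phi\subseteq X\times X$ consists of functions $g_j^{\lambda,\lambda'}\colon X\times X\times Y\to\{0,1\}$, for $0\le j\le L$ and $\lambda,\lambda'\in\Lambda_j$, with the following properties.
\begin{enumerate}
\item[(C1)] The function for $j=0$ is constantly $1$, and the function for $j=L$ is constantly $0$.
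\item[(C2)] For all $(x,x')\in\Phi$, $j\in[L]$, $\lambda,\lambda'\in\Lambda_{j-1}$ and $\mu,\mu'\in\Lambda_j$, there are tests $P\in\mathcal T(j,\lambda,\mu)$ and $P'\in\mathcal T(j,\lambda',\mu')$ such that the following holds for all $y$. If $g_{j-1}^{\lambda,\lambda'}(x,x',y)=1$ and $g_j^{\mu,\mu'}(x,x',y)=0$, then $(x,y)$ fails $P$ or $(x',y)$ fails $P'$.
\item[(C3)] All slices of $g_j^{\lambda,\lambda'}$ and of $1-g_j^{\lambda,\lambda'}$ have multiplier norm at most $\gamma$.
\end{enumerate}
\end{definition}

It is essential in (C2) that $P$ and $P'$ do not depend on $y$.

\begin{lemma}[halving]\label{lem:halving}
Consider a test system of size at most $N$. For each test $P$, let $V_P$ be a Boolean matrix that equals $1$ on all pairs that fail $P$. We can build a network with at most $N$ edges, each carrying one of the matrices $V_P$, with the following properties. A pair $(x,y)$ is connected if, for some sequence of labels, $V_P(x,y)=0$ for all its tests $P$. If $\Phi$ has a $\gamma$-coloring with $\gamma^h\le N$, then the network separates $\Phi$.
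\end{lemma}
\begin{proof}
For a dyadic interval $[i,j]\subseteq[0,L]$ and labels $\lambda\in\Lambda_i$, $\mu\in\Lambda_j$, we define a two-terminal graph $\mathcal N(i,j,\lambda,\mu)$. If $j=i+1$, it is a path with one edge for each test in $\mathcal T(j,\lambda,\mu)$. Otherwise, let $z=(i+j)/2$. For each $\nu\in\Lambda_z$, take a new copy of $\mathcal N(i,z,\lambda,\nu)$ followed in series by a new copy of $\mathcal N(z,j,\nu,\mu)$, and put these branches in parallel. The network is the graph for $[0,L]$. The bound on the number of edges and the claim on connectivity follow by induction.

Call the copies created in the recursion \emph{blocks}, and those with $j=i+1$ \emph{leaves}. For a flow $f$ and a block $\beta$, let $f(\beta)$ be the net flow through $\beta$. If $\beta_\nu^-$ and $\beta_\nu^+$ are the two blocks on branch $\nu$ of $\beta$, then flow conservation gives
\[ f(\beta_\nu^-)=f(\beta_\nu^+)\qquad\text{and}\qquad f(\beta)=\sum_\nu f(\beta_\nu^-). \]
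In a leaf $\beta$, every edge carries $f(\beta)$.

Fix $(x,x')\in\Phi$ and $y$, and omit these arguments. For two blocks $\beta,\beta'$ with the same interval and midpoint $z$, and for any flows $f,f'$, we obtain
\[ f(\beta)f'(\beta')=\sum_{\nu,\nu'}\Big[(1-g_z^{\nu,\nu'})\,f(\beta_\nu^-)\,f'(\beta'^{\,-}_{\nu'})+g_z^{\nu,\nu'}\,f(\beta_\nu^+)\,f'(\beta'^{\,+}_{\nu'})\Big]. \]
Apply this identity $h$ times, starting from $\val(f)\val(f')$. The result is a sum with one term for each pair of leaves with the same interval. The coefficient of a term is a product of $h$ functions of the form $g$ or $1-g$, which are determined by the pair of leaves.

Suppose that a coefficient equals $1$. By (C1) and induction along the expansion, the left labels of the two leaves have color $1$ and their right labels have color $0$. So the implication in (C2) applies to the two tests chosen for these leaves. Let $\chi_{e,e'}(x,x',y)$ be the coefficient of the pair of leaves if $(x,x')\in\Phi$ and $e,e'$ are the edges of the two chosen tests, and let it be $0$ otherwise. Then (S1) and (S2) hold. Each slice of $\chi_{e,e'}$ is an entrywise product of $h$ slices as in (C3) and of one Boolean matrix with constant rows. This proves (S3).
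\end{proof}

The failure matrix of a geometric test may have large rank. We make the rank small by setting aside a few pairs, which are examined directly.

\begin{definition}[$D$-algebraic test]
A test is $D$-algebraic if there are $D$ coordinates of $y$ with the following property. For each $x$, we can compute at most $N$ polynomials of degree at most $D$ in these coordinates, whose signs determine the outcome for $(x,y)$. Computing the polynomials and evaluating the test both take time $O(N^D)$.
\end{definition}

\begin{lemma}\label{lem:mask}
For every constant $D$ there is a $q$ such that the following holds. For a $D$-algebraic test $P$, we can compute in time $O(nN^q)$ a Boolean matrix $V_P$ of width $N^q$ and an implicit list of at most $n^2/N^4$ undecided pairs. We have $V_P(x,y)=1$ exactly if $(x,y)$ fails $P$ or is undecided. The list can be enumerated in time linear in its length.
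\end{lemma}
\begin{proof}
Map each $y$ to the vector of all monomials of degree between $1$ and $D$ in the $D$ coordinates. The polynomials become at most $nN$ affine functions on a space of constant dimension. Apply Theorem~\ref{thm:cutting} with $r=N^5$ to the zero sets of the non-constant functions. Assign each $y$ to a simplex that contains its image, and to the relatively open face of that simplex in which the image lies. This partitions $Y$ into $N^{O(1)}$ classes.

Call $x$ undecided for a class, and for each $y$ in it, if one of the hyperplanes of $x$ meets the interior of the simplex. At most $nN/r=n/N^4$ elements $x$ are undecided for each class. If an affine function does not have constant sign on a relatively open face, then it takes both positive and negative values there, and so its zero set meets the interior of the simplex. Hence, for every other $x$, the outcome of $P$ is the same on the whole class, and one evaluation finds it. The columns of $V_P$ within a class are equal, which gives the bound on the width.
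\end{proof}

\begin{corollary}\label{cor:list}
Let $D$ be a constant, and let $\kappa$ be sufficiently small in terms of $D$. Given a test system of size at most $N$ with $D$-algebraic tests, we can list a superset of the accepted pairs in time $O(n^2)$. Suppose that some $\Phi$ misses at most $n^2/N^{14}$ pairs of $X\times X$ and has a $\gamma$-coloring with $\gamma^h\le N$. Then the time is $O(n^2/N)$, and the list has length $O(n^2/N^3)$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:mask} to the at most $N$ tests that occur in the network of Lemma~\ref{lem:halving}, and run Algorithm~\ref{alg:pairs}. Output its result together with the at most $n^2/N^3$ undecided pairs. An accepted pair that is not undecided for any test is connected. The claim follows from Theorems~\ref{thm:pairs} and~\ref{thm:pairstime}.
\end{proof}

\section{$3$-Approximation for Nearest Neighbors under the Discrete Fr\'echet Distance}\label{sec:discrete}

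We first reduce nearest neighbor search to a listing problem, for any distance function $\dist$ that satisfies the triangle inequality and can be evaluated in time $O(N)$. Each $x$ receives its own search radius, which avoids any dependence on the spread of the input.

\begin{definition}[$c$-listing]
Radii $\rho\colon X\to\R_{>0}$ are sparse if, for every $x\in X$, at most $n/(2N^{14})$ elements $x'\in X$ satisfy $\dist(x,x')<\rho(x)$. A $c$-listing algorithm is given $X$, $Y$ and $\rho$, and reports a superset of the pairs $(x,y)$ with $\dist(x,y)<\rho(x)/c$ in time $O(n^2)$. If the radii are sparse, it must report $O(n^2/N^3)$ pairs in time $O(n^2/N)$.
\end{definition}

\begin{algorithm}[H]
\caption{Nearest Neighbors by Sampling and Listing}\label{alg:nn}
\begin{algorithmic}[1]
\Procedure{Candidate-Pairs}{$X,Y$}
\State $C\gets$ $\lceil4N^{14}\ln n\rceil$ independent uniform samples from $X$
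\For{$x\in X$}
  \State $z(x)\gets$ an element of $C$ nearest to $x$, \ $\rho(x)\gets\dist(x,z(x))$
\EndFor
\State $J\gets$ the output of $c$-listing for $\{x\in X:\rho(x)>0\}$, $Y$ and $\rho$
\State \Return the pairs in $J\cup(C\times Y)$ with their distances
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:nn}
Algorithm~\ref{alg:nn} runs in expected time $O(n^2/N)$. For each $y\in Y$, the closest returned pair that contains $y$ gives a $(1+c)$-approximate nearest neighbor of $y$. If $X=Y$, the returned pairs form a $(1+2c)$-spanner.
\end{lemma}
\begin{proof}
If $(x,y)\notin J$, then $\rho(x)\le c\dist(x,y)$. Hence $\dist(z(x),y)\le(1+c)\dist(x,y)$, and the path $x,z(x),y$ has length at most $(1+2c)\dist(x,y)$. This proves both guarantees.

For a fixed $x$, the sample misses the $\lceil n/(2N^{14})\rceil$ elements nearest to $x$ with probability at most $n^{-2}$. If it contains one of them, then at most $n/(2N^{14})$ elements are strictly closer to $x$ than $\rho(x)$. So the radii are sparse with probability at least $1-1/n$. In that case the time is $O(n^2/N)$, and otherwise it is $O(n^2N)$.
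\end{proof}

We now describe the test system for the discrete distance. In the rest of this section $\norm{\cdot}$ is the maximum norm.

\begin{lemma}\label{lem:discrete}
There is an absolute constant $c_0$ such that $d_{dF}$ in $\ell_\infty^d$ has a $2$-listing algorithm whenever $N\ge d\,m^{c_0\log m}$.
\end{lemma}
\begin{proof}
Repeat vertices so that each $x$ has $m$ vertices and each $y$ has $L=2^h$ vertices, where $m\le L<2m$. Put $r(x)=\rho(x)/2$.

A discrete matching assigns to $y_j$ a range $x_{s_j},\dots,x_{t_j}$, where $s_1=1$, $t_L=m$ and $s_{j+1}\in\{t_j,t_j+1\}$. We use the pair $(t_j,s_{j+1})$ as a label. Thus $\Lambda_0=\{(0,1)\}$ and $\Lambda_L=\{(m,m+1)\}$, and every other $\Lambda_j$ consists of the pairs $(t,s)$ with $t\in[m]$ and $s\in\{t,t+1\}$. For $\lambda=(\cdot,s)$ and $\mu=(t,\cdot)$ with $s\le t$, the set $\mathcal T(j,\lambda,\mu)$ contains the tests
\[ |x_{a,i}-y_{j,i}|<r(x)\qquad\text{for }s\le a\le t\text{ and }i\in[d]. \]
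If $s>t$, it contains a single test that always fails. The system accepts exactly the pairs with $d_{dF}(x,y)<r(x)$. Its size is at most $(4m)^hmd\le N$. Each test is decided by two linear polynomials in one coordinate of $y$.

Let $\Phi=\{(x,x'):d_{dF}(x,x')\ge r(x)+r(x')\}$. A pair outside $\Phi$ has distance less than $\max\{\rho(x),\rho(x')\}$. So for sparse radii, $\Phi$ misses at most $n^2/N^{14}$ pairs.

For $0<j<L$, give the labels $(t,\cdot)$ and $(t',\cdot)$ color $1$ exactly if the prefixes $x_1,\dots,x_t$ and $x'_1,\dots,x'_{t'}$ have distance less than $r(x)+r(x')$. The colors do not depend on $y$, so (C3) holds with $\gamma=1$.

For (C2), consider $(x,x')\in\Phi$ and labels with color $1$ at $j-1$ and color $0$ at $j$. If one of the two ranges is empty, we choose its failing test. Otherwise, suppose that $\norm{x_a-x'_{a'}}<r(x)+r(x')$ for all $a$ and $a'$ in the respective ranges. Then the matching of the prefixes, which is empty for $j=1$, extends over both ranges. This contradicts the color at $j$ if $j<L$, and it contradicts $(x,x')\in\Phi$ if $j=L$. So there are $a$, $a'$ and $i$ with $|x_{a,i}-x'_{a',i}|\ge r(x)+r(x')$. No $y$ passes both corresponding tests. Now apply Corollary~\ref{cor:list}.
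\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
If $N\ge d\,m^{c_0\log m}$, we combine Lemmas~\ref{lem:nn} and~\ref{lem:discrete}. Otherwise $n=d^{O(1)}m^{O(\log m)}$, and we compute all pairwise distances.
\end{proof}

\section{$(3+\eps)$-Approximation for Nearest Neighbors under the Continuous Fr\'echet Distance}\label{sec:continuous}

In the continuous case, a vertex of $y$ may be matched to the interior of an arbitrarily long edge of $x$. Subdividing the edges would make the running time depend on their lengths. Instead, a label specifies a position on $x$ \emph{relative to one coordinate of $y$}. The colors then depend on $y$, but only through thresholds, which Lemma~\ref{lem:interval} controls.

Let $d$ be constant. Repeat vertices so that each $x$ has $m$ vertices and each $y$ has vertices $y_0,\dots,y_L$, where $L=2^h$ and $m\le L<2m$. Given radii $\rho$, put
\[ r(x)=\frac{\rho(x)}{2+\eps},\qquad R(x)=\Big(1+\frac\eps3\Big)r(x),\qquad\xi=\frac{\eps}{3d}. \]
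Note that $2R(x)<\rho(x)$.

\begin{definition}[relative positions]
For $0<j<L$, the set $\Lambda_j$ consists of all $\lambda=(a,j',i,o)$ with $a\in[m-1]$, $j'\in[L-1]$, $i\in[d]$ and $o\in\xi\mathbb Z\cap[-2,2]$. The position $p_\lambda(x,y)$ is the number in $[a,a+1]$ closest to
\[ a+\frac{y_{j',i}+o\cdot r(x)-x_{a,i}}{x_{a+1,i}-x_{a,i}}, \]
or $a$ if the denominator is zero. The single labels in $\Lambda_0$ and $\Lambda_L$ have positions $1$ and $m$.
\end{definition}

For fixed $x$, a position is a monotone function of a single coordinate of $y$. Each set $\mathcal T(j,\lambda,\mu)$ contains one test, namely
\begin{equation}\label{eq:test}
p_\lambda\le p_\mu\quad\text{and}\quad d_F\big(x[p_\lambda,p_\mu],\,\overline{y_{j-1}y_j}\big)\le R(x),
\end{equation}
where the positions are evaluated at $(x,y)$. There are $O(m^2/\eps)$ labels for each $j$, so the size of the system is $(m/\eps)^{O(\log m)}$.

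\begin{lemma}\label{lem:complete}
If $d_F(x,y)\le r(x)$, then the system accepts $(x,y)$.
\end{lemma}
\begin{proof}
Write $r=r(x)$. There are $1=s_0\le\dots\le s_L=m$ with $d_F(x[s_{j-1},s_j],\overline{y_{j-1}y_j})\le r$ for all $j$. For $0<j<L$, choose $a$ with $s_j\in[a,a+1]$, and a coordinate $i$ in which edge $a$ has the largest extent. We have $|x(s_j)_i-y_{j,i}|\le r$. So there is an admissible offset $o$ such that $y_{j,i}+or$ is within $\xi r$ of $x(s_j)_i$, and is not beyond this value in the direction of the edge. The position $l_j$ of the label $(a,j,i,o)$ then lies in $[a,s_j]$, and $x[l_j,s_j]$ has length at most $\sqrt d\,\xi r\le\eps r/3$.

Let $t_0=1$ and $t_L=m$, and let $t_j=\max\{l_1,\dots,l_j\}$ for $0<j<L$. This sequence is non-decreasing, and $t_j$ is the position of a label in $\Lambda_j$. Since $l_j\le t_j\le s_j$ for $0<j<L$, every subcurve $x[t_j,s_j]$ has length at most $\eps r/3$.

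Now match $x[t_{j-1},t_j]$ with $x[s_{j-1},s_j]$ by the parameter pairs $(\min\{u,t_j\},\max\{u,s_{j-1}\})$, for $u\in[t_{j-1},s_j]$. The two parameters of such a pair are equal, or both lie in $[t_{j-1},s_{j-1}]$, or both lie in $[t_j,s_j]$. So the two subcurves have distance at most $\eps r/3$. By the triangle inequality, all tests of this label sequence are passed.
\end{proof}

\begin{lemma}\label{lem:algebraic}
If $N$ exceeds a suitable constant times $m^2$, then the tests~\eqref{eq:test} are $D$-algebraic, for a $D$ that depends only on $d$.
\end{lemma}
\begin{proof}
Let $\sigma(u)=(1-u)y_{j-1}+uy_j$. The test holds exactly if $p_\lambda\le p_\mu$, the start points and the end points of the two curves are within distance $R(x)$, and the following holds for all $a\le a'$ in $[m]$:
\begin{quote}
if $p_\lambda\le a$ and $a'\le p_\mu$, then there are $0\le u\le u'\le1$ with $\norm{x_a-\sigma(u)}\le R(x)$ and $\norm{x_{a'}-\sigma(u')}\le R(x)$.
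\end{quote}
Necessity is clear. For sufficiency, consider the vertices $x_a$ with $p_\lambda\le a\le p_\mu$, and let $I_a$ be the closed interval of those $u\in[0,1]$ with $\norm{x_a-\sigma(u)}\le R(x)$. Match $x_a$ to the largest left endpoint of the intervals $I_{a''}$ with $a''\le a$. This number lies in $I_a$ and is non-decreasing in $a$. Linear interpolation completes the matching.

These $O(m^2)$ conditions involve only $2d+2$ coordinates of $y$: those of $y_{j-1}$ and $y_j$, and the two named by the labels. Each condition is an instance of one of finitely many first-order formulas over the reals, and this list of formulas depends only on $d$. By quantifier elimination, each is decided by the signs of a constant number of polynomials of constant degree. Substituting the data of $x$ gives the required polynomials.
\end{proof}

\begin{lemma}\label{lem:color}
The set $\Phi=\{(x,x'):d_F(x,x')>R(x)+R(x')\}$ has a $\gamma$-coloring with $\gamma=1+4(1+\log n)^2$.
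\end{lemma}
\begin{proof}
For a pair $(x,x')$, consider the free space at radius $R(x)+R(x')$ and a cell $[a,a+1]\times[a',a'+1]$. Let $t$ be the least $s\in[a,a+1]$ such that $(s,a')$ is reachable. Let $t'$ be the least $s'\in[a',a'+1]$ such that $(a,s')$ is reachable. We set these values to $\infty$ if no such point exists. A free point $(s,s')$ of the cell is reachable if and only if
\begin{equation}\label{eq:reach}
s\ge t\quad\text{or}\quad s'\ge t'.
\end{equation}
Indeed, a monotone path to $(s,s')$ first meets the cell in its bottom or left side, which gives~\eqref{eq:reach}. The converse follows from the convexity of the free space in the cell.

For $0<j<L$, the edges named by two labels $\lambda,\lambda'$ determine a cell. Define $g_j^{\lambda,\lambda'}(x,x',y)=1$ exactly if the point $(p_\lambda(x,y),p_{\lambda'}(x',y))$ satisfies~\eqref{eq:reach} for this cell. We do not require the point to be free. In terms of indicator functions,
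\[ 1-g_j^{\lambda,\lambda'}(x,x',y)=[\,p_\lambda(x,y)<t\,]\cdot[\,p_{\lambda'}(x',y)<t'\,], \]
where $t$ and $t'$ do not depend on $y$. Consider a slice of either factor, and sort $Y$ by the coordinate named in the corresponding label. Since positions are monotone in this coordinate, the ones in each row are consecutive. Lemma~\ref{lem:interval} now gives (C3).

For (C2), let $(x,x')\in\Phi$, and suppose that both tests are passed. By the triangle inequality, the subcurves $x[p_\lambda,p_\mu]$ and $x'[p_{\lambda'},p_{\mu'}]$ have distance at most $R(x)+R(x')$. Hence a monotone path in the free space leads from $(p_\lambda,p_{\lambda'})$ to $(p_\mu,p_{\mu'})$, and in particular both points are free. If the color at $j-1$ is $1$, then the first point is reachable: it is $(1,1)$ for $j=1$, and it satisfies~\eqref{eq:reach} otherwise. So the second point is reachable as well. For $j<L$ its color is therefore $1$. For $j=L$ it is the point $(m,m)$, which contradicts $(x,x')\in\Phi$.
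\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:continuous}]
Choose $\kappa$ for the constant $D$ of Lemma~\ref{lem:algebraic}, and then a large constant $c_1$. If $n<(m/\eps)^{c_1\log m}$, we compute all pairwise distances. Otherwise the size of the test system and the time for one distance computation are at most $N$. In this case we also have $h=O(\sqrt{\log n})$, so $\gamma^h=2^{O(\sqrt{\log n}\log\log n)}\le N$.

Since $2R(x)<\rho(x)$, a pair outside $\Phi$ has distance less than $\max\{\rho(x),\rho(x')\}$. So for sparse radii, $\Phi$ misses at most $n^2/N^{14}$ pairs. By Lemmas~\ref{lem:complete}, \ref{lem:algebraic} and~\ref{lem:color}, Corollary~\ref{cor:list} yields a $(2+\eps)$-listing algorithm. Lemma~\ref{lem:nn} completes the proof.
\end{proof}

\paragraph{Optimality of the factor.}
The barrier at factor $3$ is known~\cite{Indyk01,BDNP}, and we recall the argument for our setting. The Orthogonal Vectors Hypothesis states that for every $\zeta>0$ there is a $c$ for which time $O(n^{2-\zeta})$ does not suffice to find an orthogonal pair between two sets of $n$ vectors in $\{0,1\}^{c\log n}$. Map a vector $u$ of the first set to the point with coordinates $2u_i$. Map a vector $v$ of the second set to the point with coordinates $1-2v_i$. The $\ell_\infty$ distance of the two points is $1$ if $u$ and $v$ are orthogonal, and $3$ otherwise.

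Next, map a point $z$ to the curve on the line with vertices $0,10+z_1,0,10+z_2,\dots,0$. Orthogonal pairs still have distance at most $1$. In a matching of cost less than $3$, the $i$th peak of the first curve is matched into the $i$th excursion of the second curve above $7$. This is impossible if $u_i=v_i=1$, as the two peaks then have heights $12$ and $9$. So under the hypothesis, neither Theorem~\ref{thm:continuous} nor Theorem~\ref{thm:discrete} holds with a nearest neighbor factor below $3$.

\section{Constant-Factor Approximation for $(k,\ell)$-Median}\label{sec:median}

We simplify the curves, reduce them to $\widetilde O(k)$ representatives by the successive sampling of Mettu and Plaxton~\cite{MP}, and solve the remaining problem on a sparse graph. We use Theorem~\ref{thm:continuous} with $\eps=1/2$, which gives $4$-approximate nearest neighbors and $6$-spanners, together with the following two results.

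\begin{lemma}[Buchin et al.~{\cite[Lemma 7.1]{BDG}}]\label{lem:simpl}
Given a curve $\tau$ of complexity $m$, we can compute in time $O(m^3\log m)$ a curve $\hat\tau$ of complexity at most $\ell$ such that $d_F(\tau,\hat\tau)\le4\,d_F(\tau,\sigma)$ for every curve $\sigma$ of complexity at most $\ell$.
\end{lemma}

\begin{theorem}[Thorup~\cite{Thorup}]\label{thm:thorup}
For the shortest-path metric of a connected, weighted, undirected graph, constant-factor approximations of $k$-median and of $k$-center, with centers at vertices, can be computed with high probability in time near-linear in the number of edges.
\end{theorem}

\begin{algorithm}[H]
\caption{$(k,\ell)$-Clustering by Sparsification}\label{alg:median}
\begin{algorithmic}[1]
\Procedure{Cluster}{$T,k,\ell$}
\State $P\gets\{\hat\tau:\tau\in T\}$, \ $U\gets P$, \ $Q\gets\emptyset$, \ $s\gets\lceil12k\ln n\rceil$
\While{$|U|>s$}
  \State $S\gets$ $s$ independent uniform samples from $U$, \ $Q\gets Q\cup S$
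  \State for each $p\in U$, let $a(p)$ be a $4$-approximate nearest neighbor of $p$ in $S$\label{line:assign}
  \State remove from $U$ the $\lceil|U|/2\rceil$ curves $p$ with the smallest $d_F(p,a(p))$
\EndWhile
\State $Q\gets Q\cup U$, \ $a(p)\gets p$ for all $p\in U$
\State $\mathcal G\gets$ the graph on $P$ formed by a $6$-spanner of $Q$ and all edges $\{p,a(p)\}$
\State \Return the centers that Theorem~\ref{thm:thorup} finds in $\mathcal G$, with edges weighted by $d_F$
\EndProcedure
\end{algorithmic}
\end{algorithm}

Each $\tau\in T$ is assigned to the center that is nearest to $\hat\tau$ in $\mathcal G$.

\begin{proof}[Proof of Theorem~\ref{thm:clustering}]
Let $C^*$ be an optimal solution for the objective at hand, with cost $\mathrm{OPT}$. For a curve $p$, let $o(p)$ be its distance to the nearest curve of $C^*$. By Lemma~\ref{lem:simpl}, $d_F(\tau,\hat\tau)\le4\,o(\tau)$, and hence $o(\hat\tau)\le5\,o(\tau)$. For real $z\in(0,n]$, let $\phi(z)$ be the $\lceil z\rceil$th largest value of $o$ on $P$.

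Consider a round of the loop with $|U|=u$. Fewer than $u/4$ curves have $o(p)>\phi(u/4)$. Partition the other curves of $U$ by their nearest center in $C^*$. The parts with fewer than $u/(4k)$ curves together contain fewer than $u/4$ curves. The sample misses any given one of the other parts with probability at most $e^{-s/(4k)}\le n^{-3}$. So with high probability, in every round, more than $u/2$ curves are within distance $2\phi(u/4)$ of the sample. Every curve removed in the round then satisfies
\[ d_F(p,a(p))\le8\,\phi(u/4). \]
In particular, $\max_pd_F(p,a(p))\le8\max_po(p)$. The size of $U$ at least halves in each round, so the intervals $(u/8,u/4]$ of different rounds are disjoint. Since $\phi$ is non-increasing,
\[ \sum_{p\in P}d_F(p,a(p))\le\sum_{\text{rounds}}8u\,\phi(u/4)\le64\int_0^n\phi(z)\,dz=64\sum_{p\in P}o(p). \]

Let $w(p)=o(p)+d_F(p,a(p))$. We have shown that the sum of the values $w(p)$ is $O(\mathrm{OPT})$ for the median objective, and that their maximum is $O(\mathrm{OPT})$ for the center objective. Partition $P$ by the nearest center in $C^*$. In each part, take a curve $p^*$ with the smallest $w(p^*)$ and place a center at $a(p^*)$. The distance in $\mathcal G$ from a curve $p$ of this part to $a(p^*)$ is at most
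\[ d_F(p,a(p))+6\,d_F(a(p),a(p^*))\le w(p)+6\big(w(p)+w(p^*)\big)\le13\,w(p). \]
So $\mathcal G$ has a solution of cost $O(\mathrm{OPT})$, and Theorem~\ref{thm:thorup} finds one of cost $O(\mathrm{OPT})$. Distances in $\mathcal G$ are at least the Fr\'echet distances, and replacing each $\hat\tau$ by $\tau$ adds at most $4\,\mathrm{OPT}$. All centers belong to $P$ and so have complexity at most $\ell$.

We turn to the running time. Simplification takes time $O(nm^3\log m)$. In line~\ref{line:assign} we split $U$ into $\lceil|U|/s\rceil$ batches of at most $s$ queries and apply Theorem~\ref{thm:continuous} to each. Over all rounds there are $O(n/s)$ batches, which take expected time $O(ns^{1-\kappa})+n\,\ell^{O(\log\ell)}$. The spanner has expected size and construction time $O(|Q|^{2-\kappa})+\ell^{O(\log\ell)}$. Since $|Q|\le n$ and $|Q|=O(k\log^2n)$, we have $|Q|^{2-\kappa}=\widetilde O(nk^{1-\kappa})$. Theorem~\ref{thm:thorup}, and one shortest-path computation for the assignment, take time near-linear in the size of $\mathcal G$.
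\end{proof}

\section{Conclusion}

We have shown that nearest neighbors under the Fr\'echet distance can be approximated within $3+\eps$ in strongly subquadratic time, with only a quasi-polynomial dependence on the complexity of the curves. Under the Orthogonal Vectors Hypothesis, the dependence on the complexity thus drops from exponential to quasi-polynomial exactly at factor $3$. As a consequence, constant-factor $(k,\ell)$-clustering no longer requires comparing every curve with $k$ centers.

The main open question is whether $m^{O(\log m)}$ can be replaced by a polynomial. This term comes only from the test systems of Section~\ref{sec:halving}, through which halving enforces monotonicity. A separating network of polynomial size would remove it. It also remains open whether $\kappa$ can be made independent of $d$ for the continuous distance, and whether the same approximation factor can be achieved for queries that arrive one at a time.

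\end{document}
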